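# Every polynomial-time computable real near 1 is the Turán density of a single hypergraph

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all $k\ge3$ and $1\le\ell<k$, every polynomial-time computable real in some interval $[\alpha_0,1)$ is the $\ell$-degree Turán density of a single $k$-graph. In particular, this holds for every algebraic number in the interval and for explicit transcendental numbers. This strengthens a theorem of Xiao and Yang, which prescribes the number field generated by the density but not the density itself.

## 1. Introduction

Fix $k\ge3$ and $1\le \ell<k$, and put $s=k-\ell$. The $\ell$-degree Turán density $\pi_\ell(F)$ is the limit of the maximum of $\delta_\ell(H)/\binom{n-\ell}{s}$ over $n$-vertex $F$-free $k$-graphs $H$ [LM]. Thus $\pi_1$ is the ordinary Turán density and $\pi_{k-1}$ is the codegree density. Let $\Pi^k_\ell$ be the set of all $\pi_\ell(F)$, where $F$ is a single $k$-graph.

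**Previous results for families.** Ordinary densities of finite families can be irrational [BT, P] and can have arbitrarily large algebraic degree [LP1]. Li, Liu and Liu showed that they can be transcendental, which answers a question of Fox (we rely on the account in [LL]). Densities of infinite families fill an interval ending at 1 [LP2]. Gao, Pikhurko, Rong and Sun [GPRS] realized every rational in $[0,1)$ as the codegree density of a finite family, and conjectured that one forbidden $k$-graph suffices. Tang and Zhou [TZ] extended their theorem to $\ell>k/2$.

**Previous results for single hypergraphs.** Li and Liu [LL] encoded the halting problem in the question whether the density of a 3-graph equals a fixed rational. Ai, Ding, Liu and Yang [ADLY] obtained unbounded algebraic degree for $\ell=1$ and for $k/2\le\ell\le k-2$. Chen and Liu determined the closure of $\Pi^k_1$ for large $k$ (see [XY]). The strongest realization theorem we know is due to Xiao and Yang [XY]: for all $k,\ell$ and every real number field $K$, there are $\alpha\in\Pi^k_\ell$ arbitrarily close to 1 with $\mathbb Q(\alpha)=K$.

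**New results.** Let $\mathbb P$ be the set of reals that can be approximated within $2^{-n}$ in time polynomial in $n$. It contains $\pi$, every real algebraic number $a$, and $e^a$ for every such $a$.

**Theorem 1.** *For all $k\ge3$ and $1\le\ell<k$ there is $\alpha_0<1$ such that*
$$\mathbb P\cap[\alpha_0,1)\subseteq\Pi^k_\ell .$$

Some restriction on the numbers is necessary, since $\Pi^k_\ell$ is countable. The theorem has the following consequences for all $k$ and $\ell$.

1. Every algebraic number in $[\alpha_0,1)$ lies in $\Pi^k_\ell$. The generators of a real number field are dense in $\mathbb R$, so this contains the theorem of [XY].
2. The conjecture of [GPRS] holds on $[\alpha_0,1)$, as does its analogue for every $\ell$. We do not settle it on all of $[0,1)$.
3. The transcendental numbers $1-e^{-n}$ and $1-1/(n\pi)$ lie in $\Pi^k_\ell$ for all large $n$. By the Lindemann–Weierstrass theorem, $\mathbb Q(\Pi^k_\ell)$ has infinite transcendence degree.

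**Method and credit.** Section 3 converts finite families into single hypergraphs. As in [XY] and [LL], we use a categorical product. Our argument treats all $(k,\ell)$ at once. Its threshold does not depend on the size of the forbidden hypergraphs, which is what allows one $\alpha_0$ to serve for all of $\mathbb P$. It combines the tree suspensions of [ADLY] with an elimination step in the spirit of work on Hedetniemi's conjecture [BEL, ES].

Section 4 builds a quadratic optimization problem whose optimal structure computes its own value. Computation tableaux also appear in [LL], and they are used to prescribe entropies of subshifts in [HM].

Sections 5–8 realize this problem by hypergraphs. The bounded searches there follow [LL, XY], and the cyclic colour rules go back to [MZ, GPRS].

Besides standard tools, we use one recent result.

**Transfer theorem** [ADLY, Theorem 1.1]. *If $x\in\Pi^k_1$, then $\big(\frac{k-1}{k-x}\big)^{k-1}\in\Pi^k_1$.*

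## 2. Conventions

The set $\mathbb P$ is a real closed field [Ko]. By Tarski's transfer principle, a function semialgebraic over $\mathbb Q$ maps $\mathbb P$ into $\mathbb P$. If it takes a value in $\mathbb P$ on an interval with rational endpoints, it takes that value at a point of $\mathbb P$. All our changes of parameter are of this kind. Intervals are always nondegenerate.

The *measure* of a vertex set is its proportion of all vertices. For $|S|\le k$, let $\operatorname{def}(S)$ be the probability that $S$, together with $k-|S|$ independent uniform vertices, does not form an edge. The *defect* $\operatorname{def}(H)$ is the maximum of $\operatorname{def}(S)$ over $\ell$-sets. Thus $\delta_\ell(H)/\binom{n-\ell}s=1-\operatorname{def}(H)+o(1)$. If $Z$ has measure $z$, then
$$\operatorname{def}(H[Z])\le z^{-s}\operatorname{def}(H).\tag{1}$$

By concentration and a union bound, a random vertex set of large constant size usually has defect at most $\operatorname{def}(H)$ plus an arbitrarily small constant. This remains true if a prescribed set of bounded size is included. We call this *sampling*.

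The *Lagrangian* of $H$ is the maximum of $k!\sum_{e\in H}\prod_{v\in e}x_v$ over probability vectors $x$. At a maximizer of minimal support, all vertices of the support have the same weighted degree, and every pair in the support lies in an edge inside the support [FR]. The same holds for edge-weighted graphs.

**Definition.** Let $\mathcal D$ be a class of $k$-graphs closed under subgraphs. It has *index* $c\ge1$ if the following hold.

* **(L)** It contains, for each large $n$, an $n$-vertex graph of defect at most $c^{-s}+o(1)$.
* **(U)** There is $M_0$ such that, for every $c'>c$, every sufficiently large $H$ of defect at most $(c')^{-s}$ has a subgraph outside $\mathcal D$ with at most $M_0$ vertices.

The class is *$\varepsilon$-robust* if it contains every $Q$ with the following property. There is a random map from $V(Q)$ to a member of $\mathcal D$, with independent images of the vertices, that sends each edge onto an edge with probability at least $1-\varepsilon$.

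## 3. From robust classes to single hypergraphs

**Theorem 2.** *There is $q_0=q_0(k,\varepsilon)$ such that, if some $\varepsilon$-robust class has index $c$, then $1-(q+c)^{-s}\in\Pi^k_\ell$ for all integers $q\ge q_0$.*

*Proof.* Call the class $\mathcal D$. Put
$$C=\lceil2/\varepsilon\rceil,\qquad b=2C\ell,\qquad L=bk+Ck^2,\qquad R=qk(bk+1),$$
where $q$ is large in terms of $k$ and $\varepsilon$.

Let $\mathcal D_q$ consist of the $k$-graphs whose vertices split into $q$ independent sets (*pads*) and a *core* inducing a member of $\mathcal D$. Take pads of measure $1/(q+c)$ and a core as in (L), and add every $k$-set not contained in one part. This gives members of $\mathcal D_q$ of defect $(q+c)^{-s}+o(1)$. It therefore suffices to find $F\notin\mathcal D_q$ with $\pi_\ell(F)\le1-(q+c)^{-s}$.

**Step 1: the hypergraph $F$.** A *factor* is a $k$-graph $B$ equipped with sets $X_0\subseteq\dots\subseteq X_R\subseteq V(B)$ and a family of *good* sets, such that the following hold.

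* **(F1)** $|X_0|\ge q^2$, and both $B$ and $B[X_0]$ have defect less than $q^{-s}$.
* **(F2)** All sets of size at most $\ell$ are good, and good $k$-sets are edges.
* **(F3)** Suppose $i<R$ and $S_1,\dots,S_q\subseteq X_i$ are good sets of size less than $k$. Then there is $A\subseteq X_{i+1}\setminus\bigcup_jS_j$ with $B[A]\notin\mathcal D$ such that $S_j\cup\{x\}$ is good for all $j$ and all $x\in A$.

Fix $m<1/(q+c)$, and let $H$ be large with defect less than $m^s$. We claim that $H$ contains a factor whose order is bounded independently of $m$.

Call $S$ good if $|S|<\ell$ or $\operatorname{def}(S)<m^{k-|S|}$. Then (F2) holds. If $S$ is good and $|S|<k$, Markov's inequality shows that the vertices which lie in $S$ or do not extend it to a good set have measure at most $m$. Removing these vertices for $q$ sets leaves measure at least $1-qm$. By (1), the remaining graph has defect at most $(1/m-q)^{-s}$. Since $1/m-q>c$, property (U) supplies a set $A$ as in (F3), of size at most $M_0$.

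Choose $X_0$ by sampling. Obtain $X_{i+1}$ from $X_i$ by adding one such $A$ for each tuple $(S_j)$. Finally, enlarge $X_R$ by sampling. Since $m<1/(q+1)$, the sample sizes needed for (F1) do not depend on $m$. This proves the claim.

Let $F$ be the categorical product of all factors up to this order. Its edges are the $k$-sets that project onto an edge in every coordinate. So $F$ lies in a blow-up of each factor.

A large $H$ whose defect is bounded away from $(q+c)^{-s}$ from below contains, by sampling and the claim, a positive density of copies of some factor. By Erdős's theorem [E], it contains any fixed blow-up of that factor. Hence $\pi_\ell(F)\le1-(q+c)^{-s}$.

**Step 2: light columns.** Suppose that some nonempty product of factors lies in $\mathcal D_q$. Choose one with the fewest factors, and fix its partition.

It is not a single factor. Indeed, start with all $S_j$ empty and apply (F3) repeatedly. Each set $A$ has a vertex in some pad $j$, which we add to $S_j$. Within $qk$ rounds we obtain an edge inside a pad.

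So write the product as $B\times Q$, where $B$ is one factor. For $w\in V(Q)$, consider the densities of the parts in the column $X_0\times\{w\}$. Call $w$ *heavy* if some pad has density at least $1/q$ or the core has density at least $C/q$, and assign $w$ to such a part.

Otherwise call $w$ *light*. The amounts by which the pad densities fall short of $1/q$ then sum to less than $C/q$. Thus all but at most $2C$ pads have density at least $1/(2q)$. Assign $w$ to one of these pads.

In either case, let $Y_w\subseteq X_0$ be the set of $x$ for which $(x,w)$ lies in the part assigned to $w$. Note that $|Y_w|\ge q/2$.

The vertices assigned to the core induce a member of $\mathcal D$. To see this, map each such $w$ to $(x_w,w)$, with the $x_w\in Y_w$ independent and uniform. For a given edge, the first $\ell$ choices have a repetition with probability at most $k^2/(Cq)\le1/C$. If they are distinct, the other $s$ choices fail to complete an edge with probability at most $q^{-s}/(C/q)^s\le 1/C$. Robustness applies.

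By minimality, $Q\notin\mathcal D_q$. So some edge of $Q$ has all its vertices assigned to one pad. Suppose that $s$ of them are heavy. Choose distinct $x_w\in Y_w$ for the other $\ell$. The $s$ heavy sets $Y_w$ have product measure at least $q^{-s}$, so (F1) completes this choice to an edge of $B$. This gives an edge of $B\times Q$ inside a pad, which is impossible.

Hence there are light vertices $w_1,\dots,w_\ell$ in a common edge of $Q$. In particular, they are distinct in every coordinate.

Call a pad *anchored* if it has density at least $1/(2q)$ in each of these $\ell$ columns. At most $b$ pads are unanchored. For each anchored pad $j$, choose an $\ell$-set $S_j=\{x_1,\dots,x_\ell\}\subseteq X_0$ such that every $(x_a,w_a)$ lies in pad $j$.

**Step 3: blocks.** We find $qs$ cliques of order $L$ in $Q$, called *blocks*, such that any $s$ vertices from distinct blocks form an edge with $w_1,\dots,w_\ell$.

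It suffices to do this in each factor of $Q$ and then align the choices. In a factor, choose $2qs$ lists, each of $L$ independent uniform vertices. By (F1), the expected number of lists that are not $L$-cliques is at most $2qsL^k(q^{-s}+k^2q^{-2})$. The expected number of failing $s$-tuples is at most $(2qsL)^sq^{-s}$. Both bounds are $O_{k,\varepsilon}(1)$. For some outcome, deleting one list for each failure leaves at least $qs$ lists.

**Step 4: the contradiction.** We proceed in stages, using a new block in each stage. At the start of each stage, reset $S_j=\varnothing$ for the unanchored pads.

A stage consists of rounds. In each round take $A$ from (F3), and let $W$ be the set of unused vertices of the current block. We shall always have $|W|\ge L-bk=Ck^2$.

The set $A\times W$ is not contained in the core. Otherwise, the random map $x\mapsto(x,w_x)$, with the $w_x\in W$ independent and uniform, would show that $B[A]\in\mathcal D$. So some $(x,w)\in A\times W$ lies in a pad $j$. Add $x$ to $S_j$ and declare $w$ used. If $j$ is anchored, end the stage.

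An unanchored $S_j$ cannot reach size $k$. It would be an edge of $B$, paired with distinct vertices of a clique of $Q$, giving an edge inside pad $j$. Thus each stage ends within $bk+1$ rounds.

Within $qs$ stages, and hence within $R$ rounds, some anchored $S_j$ reaches size $k$. It is an edge of $B$, paired with $w_1,\dots,w_\ell$ and $s$ vertices from distinct blocks. This is again an edge inside a pad. The contradiction shows that $F\notin\mathcal D_q$. ∎

## 4. A quadratic problem with prescribed value

A *typed graph* is a complete graph whose pairs carry types from a finite set $\Sigma$. For a probability vector $x$ on its vertices, let $g_\sigma(x)=\sum x_ux_v$, summed over ordered pairs of type $\sigma$. Given a countable typed graph $T$, call a finite typed graph *$M$-local* if every set of at most $M$ of its vertices has a type-preserving injection into $T$.

**Proposition 3.** *There are a finite set $\Sigma$, a surjection $\tau:[N]\to\Sigma$, a closed interval $I\subset(0,N)$ with rational endpoints, and $\nu>0$ with the following property. Write $g=\sum_{j=1}^N g_{\tau(j)}$. For every $\gamma\in I\cap\mathbb P$ there are $T$, $M$ and numbers $\gamma_\sigma$ with $\sum_j\gamma_{\tau(j)}=\gamma$ such that:*

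* **(T1)** *$T$ has a root $o$ and a graph of special pairs of maximum degree at most 13. The type of a non-special pair depends only on whether it contains $o$. Infinitely many vertices are spare, meaning that they lie in no special pair.*
* **(T2)** *The vector $(\gamma_\sigma)$ is a limit of vectors $(g_\sigma(x))$, where the $x$ are finitely supported probability vectors on $T$.*
* **(T3)** *Every probability vector $x$ on an $M$-local graph satisfies*
$$g(x)\le\gamma-\nu\sum_{j}\big(g_{\tau(j)}(x)-\gamma_{\tau(j)}\big)^2 .$$

*Proof.* We work with $g=\sum_\sigma w_\sigma g_\sigma$ for fixed positive rational weights $w_\sigma$. Clearing denominators and taking $|\tau^{-1}(\sigma)|=w_\sigma$ gives the stated form. Put
$$\rho=1/20,\qquad K=1+8\rho^2,\qquad \eta=10^{-5}.$$

**Step 1: digits.** Let $h_b(\kappa)=1+\rho^2-b^2/\kappa$. Then $h_b(\kappa)=\kappa$ exactly when $b^2=\kappa(1+\rho^2-\kappa)$. For $\kappa$ slightly above 1, this gives $b\in(\rho-\eta,\rho)$. Fix a closed interval $J\subset(1,1.1)$ of such $\kappa$, with rational endpoints.

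By perturbing $b$, we see that each $\kappa\in J$ lies in $h_b(\operatorname{int}J)$ for some rational $b\in(\rho-\eta,\rho)$. By compactness there are finitely many such *digits* $b$, and a rational $\delta>0$, such that the $3\delta$-neighbourhood of each point of $J$ lies in some $h_b(J)$.

Let $I=\{K+1/(2+\kappa):\kappa\in J\}$, and write $\gamma=K+1/(2+\kappa_0)$ with $\kappa_0\in J\cap\mathbb P$. Given $\kappa_{d-1}\in J$, compute it within $\delta$. Let $b_d$ be the first digit $b$ for which $h_b(J)$ contains the $\delta$-neighbourhood of this approximation. Define $\kappa_d\in J$ by
$$\kappa_{d-1}=1+\rho^2-b_d^2/\kappa_d .\tag{2}$$
The maps $h_b^{-1}$ are finitely many rational Möbius maps, each Lipschitz near $h_b(J)$. Thus $O(d)$ bits of $\kappa_0$ suffice, and $b_d$ is computable in time polynomial in $d$.

**Step 2: a machine.** Fix the following deterministic one-tape machine, independent of $\gamma$. Its tape has length $2^d$ and marked ends, and initially holds a program followed by blanks. The machine finds $d$ in $O(d2^d)$ steps, by repeatedly crossing out every second remaining square on a spare track. It then runs the program on input $d$, as a universal machine. Finally it writes the output in the first square and idles.

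Use a polynomial-time program for $d\mapsto b_d$. There is $d_0\ge1$ such that, for $d>d_0$, the run stays on the tape and finishes within $4^d-1$ steps. Its space-time diagram is the unique filling of a $2^d\times4^d$ rectangle that obeys these local rules:

* the bottom row starts with the head, the program and a blank;
* in the bottom row, blanks are followed by blanks;
* each later symbol is the prescribed function of the at most three symbols below it.

**Step 3: the graph $T$.** Its vertices are countably many spare vertices and the *cells* $(d,i,j)$, where $d\ge0$, $0\le i<2^d$ and $0\le j<4^d$. We call $d$ the depth. The root is $o=(0,0,0)$. The parent of $v=(d,i,j)$ is $v^-=(d-1,\lfloor i/2\rfloor,\lfloor j/4\rfloor)$, so each cell has eight children. The cells $z_d=(d,0,4^d-1)$ form a path, the *spine*.

The *address* of a cell records $d\bmod3$, $i\bmod2$, $j\bmod4$, and which sides of its rectangle it touches. The *symbol* of a cell is entry $(i,j)$ of the space-time diagram if $d>d_0$, and blank otherwise. For $d>d_0$, the symbol of $z_d$ therefore shows $b_d$.

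There are two kinds of special pair.

* A *tree pair* is a pair $vv^-$. Its type records the address of $v$, whether $v^-=o$, and the digit $b_d$ if $v=z_d$.
* A *grid pair* consists of two horizontally or vertically adjacent cells of equal depth. Its type records the direction, and the address and symbol of the first and of the second cell.

Every other pair has one of two types, according to whether it contains $o$. Let $\Sigma$ be the set of all possible such records. It does not depend on $\gamma$, and (T1) holds.

Put $(b(v),\kappa(v))=(b_d,\kappa_d)$ if $v=z_d$, and $(b(v),\kappa(v))=(\rho,1)$ off the spine. By (2), every cell $v$ satisfies
$$K=\kappa(v)+\sum_{u:\,u^-=v}b(u)^2/\kappa(u).\tag{3}$$
The weight of a pair is $K$, plus 1 if it contains $o$, plus $b(v)$ if it is the tree pair $vv^-$. This depends only on its type. Some weight is $K+1>\max I$, so $I\subset(0,N)$ after clearing denominators.

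**Step 4: the structure of an $M$-local graph $G$.** Take $M$ large in terms of $d_0$ and the program. We may assume $|G|>M$, since otherwise we embed $G$ in $T$ and add vertices of weight zero. A *chart* is a type-preserving injection of at most $M$ vertices of $G$ into $T$.

Suppose that some pair of $G$ has a type involving $o$. Charts show that such pairs are exactly those containing one vertex $o'$. We include $o'$ and two further vertices in every chart, so that $o'$ is sent to $o$.

Call a walk $o'=v_0,v_1,\dots$ *descending* if each $v_{t-1}v_t$ has a tree type with depth residue $t\bmod 3$. At a cell of depth $e$, the pair to the parent has residue $e$ and the pairs to the children have residue $e+1$. Hence a chart sends $v_{t-2},v_{t-1},v_t$ to a grandparent, parent and child. It follows that:

* every tree pair at $v_t$, other than $v_{t-1}v_t$, extends the walk;
* the addresses along the walk are those along a unique downward path from $o$ in $T$;
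* the walk is determined by these addresses, since siblings have distinct addresses;
* the walk is determined by its last vertex, since a cell has at most one parent.

So the component of $o'$ in the graph of tree pairs is identified with a set $D$ of cells closed under taking parents. The identification preserves the types of tree pairs, except possibly for digits. If there is no $o'$, put $D=\varnothing$.

Let $d$ be the least depth of a cell outside $D$.

*Claim.* Special pairs of $T$ between cells of depth less than $d$ have the same type in $G$. Cells of depth less than $d-1$ lie in no other special pair of $G$.

A chart containing all cells of $D$ of depth at most $d_0$ is the identity on them. For $d_0<e<d$ we use induction on the depth $e$. Along with each cell under consideration, put its $d_0+1$ nearest ancestors in the chart. Its image then has the same address and has depth greater than $d_0$.

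Two adjacent cells of depth $e$ have equal or adjacent parents. By induction, the images of the parents have the same relative position. The addresses fix the positions within the parents, so the images of the two cells also have the same relative position. The two cells therefore form a grid pair of $G$ with the correct direction and addresses.

Each such pair assigns symbols to its two cells. These assignments agree, because all pairs at a cell fit in one chart. A chart maps a bounded connected set of cells of depth $e$ by a translation that respects the sides of the rectangle. So the assigned symbols obey the local rules, and they form the true diagram. A chart around $z_e$ now shows that the digit on $z_{e-1}z_e$ is $b_e$.

Finally, the address of a cell determines how many special pairs contain it. A cell of depth less than $d-1$ already has that many. This proves the claim.

**Step 5: optimization.** For a square-summable vector $x$ on the cells, put
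$$f(x)=K+2x_o(1-x_o)-K\|x\|^2+2\sum_{v\ne o}b(v)x_vx_{v^-}.$$
By (3),
$$f(x)=K+2x_o-(2+\kappa_0)x_o^2-\sum_{v\ne o}\kappa(v)\Big(x_v-\frac{b(v)}{\kappa(v)}x_{v^-}\Big)^2 .$$
The maximum of $f$ is $\gamma$. It is attained at the vector $\xi$ with $\xi_o=1/(2+\kappa_0)$ and $\xi_v=\xi_{v^-}b(v)/\kappa(v)$.

The ratio $b(v)/\kappa(v)$ equals $\rho$ off the spine and lies in $[\rho/2,\rho]$ on it. Thus $\sum\xi_v\le\frac13\sum_e(8\rho)^e<1$. Truncate $\xi$ at a large depth, and spread the remaining mass evenly over many spare vertices. Define $\gamma_\sigma$ as the limit of $g_\sigma$ along these vectors. Then (T2) holds, and $\sum w_\sigma\gamma_\sigma=f(\xi)=\gamma$.

Now let $x$ be a probability vector on $G$. Put $x_v=0$ for cells outside $D$, and set
$$E^2=\sum_{\text{cells }v}(x_v-\xi_v)^2+\sum_{v\in V(G)\setminus D}x_v^2 .$$
Some cell of depth $d$ is missing, and $\xi$ is smallest at $z_d$ among the cells of that depth. Hence
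$$E\ge\xi_{z_d}\ge\tfrac14(\rho/2)^d.\tag{4}$$

In both $T$ and $G$, the graph of tree pairs has maximum degree at most 9, and $K-9\rho\ge\frac12$. If all digits in $D$ were correct, expanding $f$ about $\xi$ would therefore give $g(x)\le\gamma-E^2/2$.

By the claim, wrong digits occur only on pairs $z_{t-1}z_t$ with $t\ge d\ge1$. Since $\xi_{z_{d-1}}\le40\xi_{z_d}\le 40E$, they contribute at most
$$2\eta\sum_{t\ge d-1}x_{z_t}^2\le4\eta\Big(E^2+\sum_{t\ge d-1}\xi_{z_t}^2\Big)\le4\eta\cdot2001E^2\le E^2/4 .$$
So $g(x)\le\gamma-E^2/4$.

It remains to show that $g_\sigma(x)=\gamma_\sigma+O(E)$, with an absolute constant. For a special type $\sigma$, the form $g_\sigma$ has operator norm at most 13. Replacing $x$ by the restriction of $\xi$ to $D$ thus changes $g_\sigma$ by $O(E)$. By the claim, the resulting sum differs from $\gamma_\sigma$ only in pairs with both ends at depth at least $d-1$. These contribute
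$$O\Big(\sum_{e\ge d-1}(8\rho^2)^e\Big)=O\big((\rho/2)^d\big)=O(E),$$
by (4) and the inequality $8\rho^2\le\rho/2$.

The two non-special types follow by subtraction. Indeed, the pairs containing the root have total mass $2x_o(1-x_o)$, and all pairs have total mass $1-\|x\|^2$. This proves (T3). ∎

## 5. Schemes

Let $T$ be as in Proposition 3. A *scheme* consists of:

* a finite set of colours;
* a finite list of vertex-coloured $k$-graphs, called *prohibitions*;
* an assignment of types to certain $k$-multisets of colours, each having a designated colour that occurs exactly twice.

An edge with such a multiset *demands* the assigned type for its two vertices of the designated colour. A colouring of $H$ is *valid* if no prohibition has a colour-preserving homomorphism to $H$, and some map $\phi:V(H)\to V(T)$ sends every demanded pair to a pair of the demanded type. The *class* of the scheme consists of the $k$-graphs that have a valid colouring. It depends on $\gamma$ only through $T$.

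**Lemma 4.** *The class of a scheme is $\varepsilon$-robust for some $\varepsilon>0$ independent of $\gamma$.*

*Proof.* Suppose there are $p$ colours and each prohibition has at most $e$ edges. Put $\varepsilon=p^{-k}/(2000+e)$. Let $f:V(Q)\to V(H)$ be a random map as in the definition, where $H$ has a valid colouring with map $\phi$.

Give each $v\in V(Q)$ the most likely colour of $f(v)$, and condition $f(v)$ on having that colour. Each edge now fails with probability at most $1/(2000+e)$. If a prohibition mapped to $Q$, then with positive probability it would map to $H$. So no prohibition maps to $Q$.

If $\phi(f(v))$ takes some value with probability at least $1/32$, let $\phi'(v)$ be such a value. Otherwise let $\phi'(v)$ be a spare vertex not used for any other vertex. In the second case, $\phi(f(v))$ avoids any given 15 vertices with probability more than $1/2$. These may be taken to be the root, a given vertex and its special neighbours.

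So for distinct $u,v$, by (T1), the pair $\phi(f(u)),\phi(f(v))$ has the same type as $\phi'(u),\phi'(v)$ with probability at least $1/1024$. Here equality counts as an additional type. If an edge makes a demand on $uv$, then with positive probability this event occurs and the edge is preserved. Hence $\phi'$ meets every demand. ∎

We shall verify (U) by *queries*. Suppose a procedure inspects $H$ freely and adaptively asks for the colours of boundedly many vertices. Suppose that, whatever the answers, it outputs a bounded subgraph that contains the queried vertices and has no valid colouring agreeing with the answers. Then the union of the outputs over all answer sequences is a bounded subgraph with no valid colouring. We may therefore assume that no bounded subgraph contradicts the answers, and seek a contradiction.

## 6. A scheme for $\ell=1$

This section and the next prove the following statement.

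**Proposition 5.** *For all $k,\ell$ there are a scheme and an interval $J_0\subset[1,\infty)$ such that every $c\in J_0\cap\mathbb P$ is the index of its class for some $\gamma\in I\cap\mathbb P$.*

Let $\ell=1$, and let $r$ be large in terms of $k$, $N$ and $\nu$. Define a countable $k$-graph $\Theta$ with $r$ parts. These are singletons $Y_i$ and copies $T_i$ of $T$, for $i\in\mathbb Z_N$, and $r-2N$ further singletons, called *plain*. There are two kinds of edge.

* **(E1)** Sets with vertices in $k$ distinct parts, at most two of which are not plain.
* **(E2)** Sets consisting of a pair of type $\tau(j)$ in $T_i$, the vertex $Y_{i+j}$, and $k-3$ plain vertices, where $i\in\mathbb Z_N$ and $j\in[N]$.

The $k$-graphs with a homomorphism to $\Theta$ form the class of a scheme whose colours are the parts.

**The optimum.** Let $\Phi(y_1,\dots,y_N)$ be the supremum of $\sum_jy_jg_{\tau(j)}(x)$ over probability vectors $x$ on $M$-local graphs. It is 1-Lipschitz in each variable. If the $y_j$ have mean $\bar y>0$, then (T2), (T3) and completing the square give
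$$\Phi(\bar y\mathbf 1)=\gamma\bar y,\qquad \Phi(y)\le\sum_jy_j\gamma_{\tau(j)}+\frac{\|y-\bar y\mathbf 1\|^2}{4\nu\bar y}.\tag{5}$$

Let $u=(p,y,t)$ be a probability vector listing the masses of the plain parts, the $Y_i$ and the $T_i$. Writing $e_j$ for the elementary symmetric polynomials, put
$$\frac{\Psi(u)}{k!}=e_k(p)+e_{k-1}(p)e_1(y,t)+e_{k-2}(p)e_2(y,t)+\tfrac12e_{k-3}(p)\sum_it_i^2\,\Phi(y_{i+1},\dots,y_{i+N}).$$
This is the supremum of the Lagrangian polynomial with these part masses, when the $T_i$ are replaced by arbitrary $M$-local graphs.

Let $u$ maximize $\Psi$, and let $m$ be its largest coordinate. All estimates below are as $r\to\infty$, uniformly in $\gamma$. The parts are independent, so $\Psi(u)\le1-m^k$. The plain vertices form a clique, so $\Psi(u)\ge1-O(1/r)$. Thus $m=o(1)$.

Each term of $\Psi-k!e_k$ has degree at least three in the $2N$ variables $y,t$. This difference is therefore $O(m^2)$-Lipschitz in each coordinate near $u$. Moving mass from a largest coordinate to a smallest one increases $k!e_k$ at rate $\Omega(m-\min u)$. So $m-\min u=O(m^2)$, and every coordinate is $(1+o(1))/r$.

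Now replace $y$ and $t$ by the constant vectors with the same means $\bar y$ and $\bar t$, and let $\Delta$ be the change in $(y,t)$. The third term of $\Psi/k!$ increases by $\frac12e_{k-2}(p)\|\Delta\|^2=\Omega(\|\Delta\|^2)$.

The cubic $\sum_{i,j}t_i^2y_{i+j}\gamma_{\tau(j)}$ is invariant under rotation of the indices. Its derivative in direction $\Delta$ therefore vanishes at the averaged point. Together with (5), this shows that the last term of $\Psi/k!$ decreases by at most $O(\|\Delta\|^2/r)$. Hence $\Delta=0$.

It follows that $\max\Psi=\Lambda(\gamma)$, where $\Lambda(\gamma)$ is the maximum obtained by making $y$ and $t$ constant and replacing the last sum by $N\bar t^{\,2}\bar y\gamma$. The function $\Lambda$ is continuous, semialgebraic over $\mathbb Q$, and less than 1 on $I$. It is not constant, because the maximizer at the left endpoint of $I$ has positive coordinates. It remains to show that the class has index $(1-\Lambda(\gamma))^{-1/s}$.

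**Property (L).** By (T2), finite subgraphs of $\Theta$ have Lagrangians tending to $\Lambda(\gamma)$. Their optimal blow-ups are asymptotically regular and belong to the class.

**Property (U).** If $\operatorname{def}(H)<1-\Lambda(\gamma)$, then $H$ has a subgraph $G$ with Lagrangian greater than $\Lambda(\gamma)$ in which every pair lies in an edge.

Take $a_r$ large in terms of $k,r,M$, and put $a_i=a_r(1+ra_{i+1})$ for $0\le i<r$. Suppose that all subgraphs of $G$ with at most $ka_0^2$ vertices map to $\Theta$. By including edges that cover its pairs, we see that every set of at most $a_0$ vertices *embeds* in $\Theta$.

Call a set $A$, coloured with distinct colours, *viable* if $G[A\cup X]$ has an embedding respecting these colours whenever $|X|\le a_{|A|}$. The empty set is viable. Choose a largest viable $A$.

For each $v\notin A$ and each unused colour, some set of at most $a_{|A|+1}$ vertices prevents $v$ from receiving that colour. Add these sets to $X$ before embedding. We find that, whenever $|X|\le a_r$, the graph $G[A\cup X]$ has an embedding that respects the colouring of $A$ and uses no other colour. Call such an embedding *tame*.

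A tame embedding sends each $v\notin A$ into some $T_i$ that contains the image of a vertex $a\in A$. Fix an edge through $v$ and $a$, for each such $a$, and include these edges in the embedded set. By (E1) and (E2), the vertices $v$ and $a$ have the same colour exactly when their edge contains a vertex of $A$ coloured by some $Y_j$. So the colour of $v$ does not depend on the tame embedding.

This colours all of $G$. Each singleton colour is used at most once, and every edge has the colour pattern of (E1) or (E2). Each pair coloured $T_i$ lies in an edge, which demands a type for it. Tame embeddings show that this type is unique and that the resulting typed graphs are $M$-local. The Lagrangian of $G$ is therefore at most $\max\Psi=\Lambda(\gamma)$, a contradiction. ∎

## 7. A scheme for $\ell\ge2$

Let $p$ be a large odd integer. The colours are the elements of $\mathbb Z_p$ and three further colours $U,W,X$. For $i\in\mathbb Z_p$, put $R_i=\{i+2,\dots,i+\ell+1\}$. Choose disjoint subsets $R_U,R_W$ of size $\ell$ and $C_1,\dots,C_{2N}$ of size $\ell-1$ in $\mathbb Z_p$, with all their elements at pairwise cyclic distance greater than $k$.

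The *keys* are the sets $R_i$ for $i\ne X$, and the sets $C_a\cup\{U\}$. An edge is allowed only if its colour multiset has one of the following forms.

* **(A)** $R_i$ together with $s$ copies of $i$, where $i\ne X$.
* **(B)** $C_a\cup\{U\}$ together with $s-1$ copies of $X$ and one further colour $Z\in\{U,W,X\}$.
* **(C)** A multiset that contains no key, meets $\mathbb Z_p$, and contains $i+2$ whenever it contains $i\in\mathbb Z_p$ at least $\ell$ times.

Each multiset in (A) or (B) contains exactly one key. It also satisfies the last two conditions of (C).

An edge of form (B) with $Z\ne X$ gives the *mark* $a$ to its pair coloured $U,Z$. We prohibit a $UW$-pair with more than $N$ marks. For $a\in[N]$, we prohibit a $UU$-pair with both marks $a$ and $a+N$, and either of these marks on a $UU$-pair demands the type $\tau(a)$. This defines the scheme.

Put $\theta=\frac12+\frac{\gamma}{2N}<1$. Define $\zeta\in(0,1)$ and $m$ by
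$$\zeta^s+s\theta\zeta^{s-1}=1,\qquad m=\frac1{p+2+\zeta}.\tag{6}$$
We show that the index is $(1-m^s)^{-1/s}$. This is a nonconstant continuous semialgebraic function of $\gamma$, so Proposition 5 follows.

**Property (L).** Give $X$ measure $\zeta m$ and every other colour measure $m$. By (T2) and (T3), there is a finite subset of $T$ on which the maximum $\gamma'\le\gamma$ of $g$ is arbitrarily close to $\gamma$. Blow up an optimal weighting of it on $U$. For $v\in U$, let $d_a(v)=d_{a+N}(v)$ be the weight of the vertices joined to $v$ by type $\tau(a)$. Optimality gives $\sum_{a\le N}d_a(v)=\gamma'$.

For each $a\in[N]$ and each pair of type $\tau(a)$, choose one of the marks $a$ and $a+N$ at random. Put $\theta'=\frac12+\frac{\gamma'}{2N}$. For $v\in U$, the $2N$ numbers $\theta'-d_a(v)/2$ lie in $[0,1]$ and sum to $N$. They are therefore the marginals of a random $N$-subset of $[2N]$. Mark each pair $vw$ with $w\in W$ by such a subset.

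Make all choices independently. With high probability, for every $a$, each $v\in U$ lies in $(\theta'm+o(1))n$ pairs with mark $a$.

Include all edges of forms (A) and (C). Include the edges of form (B) that have $Z=X$ or give one of the chosen marks. This colouring is valid. We compute $1-\operatorname{def}(S)$ for an $\ell$-set $S$, up to $o(1)$.

* If the colours of $S$ form a key $R_i$, the value is $m^s$.
* If they form a key $C_a\cup\{U\}$, the value is $(\zeta^s+s\theta'\zeta^{s-1})m^s$. This tends to $m^s$ as $\gamma'\to\gamma$.
* Otherwise, add $s$ new colours from $\mathbb Z_p$, as follows. If $S$ is monochromatic of colour $i\in\mathbb Z_p$, start with $i+2$. Choose each other new colour outside $R_U\cup R_W\cup\bigcup_a C_a$ and at distance at least two from all colours already present. The result has form (C), so the value is at least $m^s$.

This proves (L).

**Property (U).** Let $H$ be large with $1-\operatorname{def}(H)\ge m_1^s$, where $m_1>m$. After decreasing $m_1$ slightly, assume that $m_1n$ is an integer.

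Query $p\ell$ disjoint edges. This finds $\ell$ vertices of one colour $i\in\mathbb Z_p$. Query $\ell$ edges through these vertices that are otherwise disjoint. This finds $\ell$ vertices of colour $i+2$. Since $p$ is odd, repetition gives a vertex $z_j$ of every colour $j\in\mathbb Z_p$.

For $i\ne X$, let $P_i$ be the set of other vertices in edges containing $\{z_j:j\in R_i\}$. It has measure at least $m_1$. By (A), a single edge forces any given vertex of $P_i$ to have colour $i$. We may therefore assume that the $P_i$ are disjoint. Shrink each to measure exactly $m_1$. The remaining vertices have measure $1-(p+2)m_1<\zeta m_1$.

For $v\in P_U$ and $x\in P_U\cup P_W$, say that $vx$ has mark $a$ if some edge contains $v$, $x$ and all $z_j$ with $j\in C_a$. Let $n_a(v)$ be the number of such $x$.

By (B), an edge through $\{v\}\cup\{z_j:j\in C_a\}$ has at most one further vertex in $\bigcup_iP_i$, and that vertex lies in $P_U\cup P_W$. Hence
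$$m_1^s<(\zeta m_1)^s+s(\zeta m_1)^{s-1}n_a(v)/n .$$
By (6), $n_a(v)>\theta m_1n$. Summing over $a$, the pairs at $v$ carry more than $(N+\gamma)m_1n$ marks. At most $Nm_1n$ of these marks are on pairs into $P_W$. So more than $\gamma|P_U|$ are on pairs inside $P_U$.

All marks on a pair inside $P_U$ must demand the same type $\sigma$, and then there are at most $|\tau^{-1}(\sigma)|$ of them. Give the pair this type and this weight, and give unmarked pairs weight zero. The resulting quadratic form exceeds $\gamma$ at the uniform vector on $P_U$.

The support of a maximizer of minimal support has all its pairs marked. It is thus a typed graph on which $g$ exceeds $\gamma$. By (T3), it is not $M$-local. So some set of at most $M$ vertices, together with the edges forcing their colours and marks, admits no map $\phi$. This bounded subgraph contradicts the answers, which proves (U) and Proposition 5. ∎

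## 8. Proof of Theorem 1

Proposition 5 gives only a short interval of indices. For $\ell\ge2$, we lengthen it by adding colours to the scheme. Edges that meet a new colour make no demands.

**Lemma 6.** *Let $\ell,s\ge2$. There are two extensions of a scheme, independent of $\gamma$, that change the index $c$ to $c+1$ and to $h(c)=c(1+y)$, respectively. Here $y>0$ solves $y^s+sy^{s-1}=c^{-s}$.*

*Proof.* Fix $t\in\{0,1\}$. Add a colour $Z$, and prohibit edges with at most $t$ vertices not coloured $Z$. (The corresponding two-part construction appears in [ADLY].) Put $\varphi_j^{\,i}=\Pr[\operatorname{Bin}(j,1-x)\le i]$, where $x\in(0,1)$ is determined by
$$\varphi_s^{\,t}=(1-x)^sc^{-s}.$$
We show that the new index is $c/(1-x)$. This equals $c+1$ for $t=0$ and $h(c)$ for $t=1$.

For (L), give $Z$ measure $x$ and put an old near-extremal graph on the rest. Add all allowed edges that meet $Z$. An $\ell$-set $S$ meeting $Z$ has $\operatorname{def}(S)\le\varphi^{\,t}_s+o(1)$. Since $\ell>t$, an $\ell$-set avoiding $Z$ has $\operatorname{def}(S)\le(1-x)^sc^{-s}+o(1)$.

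For (U), let $\operatorname{def}(H)$ be less than $\varphi^{\,t}_s$ by a fixed margin. By (1) and the old property (U), boundedly many queries find a vertex of colour $Z$ in any set of measure at least $1-x$. Start with an $\ell$-set $S$ of colour $Z$.

We maintain that $|S|=k-j$, that at most $t-i$ vertices of $S$ are not known to have colour $Z$, and that $\operatorname{def}(S)<\varphi^{\,i}_j$. Initially $j=s$ and $i=t$.

If some $v\notin S$ has $\operatorname{def}(S\cup\{v\})<\varphi^{\,i-1}_{j-1}$, add it and decrease $i$. This cannot happen when $i=0$. Otherwise, the identity
$$\varphi^{\,i}_j=x\varphi^{\,i}_{j-1}+(1-x)\varphi^{\,i-1}_{j-1}$$
shows that the vertices $v\notin S$ with $\operatorname{def}(S\cup\{v\})<\varphi^{\,i}_{j-1}$ have measure greater than $1-x$. Add one of colour $Z$. When $j=0$, the set $S$ is a prohibited edge. ∎

**Lemma 7.** *Let $s=1$, and let $2\le D\le P$ be integers. There is an extension of a scheme, independent of $\gamma$, that changes the index $c$ to $c+P/D$.*

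*Proof.* Add colours $Z_i$ for $i\in\mathbb Z_P$. Prohibit an edge that has $\ell$ vertices of colour $Z_i$ and its remaining vertex in one of $Z_i,\dots,Z_{i+D-1}$. Put $\mu=1/(c+P/D)$.

For (L), give each $Z_i$ measure $\mu/D$, and put an old near-extremal graph on the remaining measure $c\mu$. Add all allowed edges that meet a new colour. An $\ell$-set inside the old graph or inside one $Z_i$ misses measure at most $\mu+o(1)$. Any other $\ell$-set misses at most two of the new classes.

For (U), suppose $\operatorname{def}(H)\le\mu'<\mu$. Call $i$ *active* once the queries have found an $\ell$-set $S_i$ of colour $Z_i$. Let $M_i$ be the set of vertices that do not form an edge with $S_i$. It has measure at most $\mu'$.

A vertex can receive an active colour $Z_j$ only if it lies in $M_i$ for every active $i\in\{j-D+1,\dots,j\}$. Let $Y$ be the set of vertices that pass this test for some active $j$.

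We claim that $Y$ has measure at most $P\mu'/D$. If no index is active, then $Y$ is empty. Otherwise extend the active set periodically to $\mathbb Z$. Start at an active $i_0$, and let $i_{t+1}$ be the least active integer that is at least $i_t+D$. The windows $[i_t,i_t+D)$ cover all active integers from $i_0$ onwards. At most $wP/D+1$ windows start in the first $w$ periods, and each vertex of $Y$ lies in $M_{i_t}$ for at least $w$ of them. Letting $w\to\infty$ proves the claim.

By (1) and the old property (U), the unqueried vertices outside $Y$ contain a bounded subgraph outside the old class. Query it. One of its vertices has a new colour, and that colour was not yet active. This can happen at most $P\ell$ times, so we reach a contradiction after boundedly many queries. ∎

We need one more observation. Let $h$ be continuous, with $h(c)>c$ for all $c$ and $h(c)-c\to0$ as $c\to\infty$. For a large integer $a$, the interval $J_0+a$ contains $[c_0,h(c_0)]$ for some rational $c_0$. The iterates of $c_0$ tend to infinity, since $h$ has no fixed point. Therefore:

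$(*)$ *The images of $J_0+a$ under the iterates of $h$ cover $[c_0,\infty)$, and finitely many of them cover $[c_0,c_0+1]$.*

**Proof of Theorem 1 for $\ell\ge2$.** If $s\ge2$, the function $h$ of Lemma 6 satisfies $0<h(c)-c\le c^{-1/(s-1)}$, so $(*)$ applies. If $s=1$, choose $D\ge2$ with $1/D$ less than the length of $J_0$, and apply Lemma 7 for $D\le P\le2D$.

In both cases, Proposition 5 yields *finitely many* schemes whose classes, as $\gamma$ varies, realize every index in $[c_0,c_0+1]\cap\mathbb P$ for some $c_0$. By Lemma 4, all these classes are $\varepsilon$-robust for one $\varepsilon$. Take $q_0$ from Theorem 2, and put $\alpha_0=1-(q_0+c_0)^{-s}$.

Given $\alpha\in\mathbb P\cap[\alpha_0,1)$, write $(1-\alpha)^{-1/s}=q+c$ with an integer $q\ge q_0$ and $c\in[c_0,c_0+1]\cap\mathbb P$. Theorem 2 gives $\alpha\in\Pi^k_\ell$.

**Proof of Theorem 1 for $\ell=1$.** Let $\mathcal C=\{c\ge1:1-c^{-s}\in\Pi^k_1\}$. By Proposition 5, Lemma 4 and Theorem 2, this set contains $(J_0+a)\cap\mathbb P$ for all large integers $a$. By the transfer theorem, it is closed under the function $h$ defined by
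$$1-h(c)^{-s}=(1+c^{-s}/s)^{-s}.$$
Here $0<h(c)-c=O(c^{1-s})$, and $s=k-1\ge2$. By $(*)$, the set $\mathcal C$ contains $[c_0,\infty)\cap\mathbb P$. Take $\alpha_0=1-c_0^{-s}$. ∎

## References

* [ADLY] J. Ai, L. Ding, H. Liu, H. Yang, *Tree suspensions and transfer functions for single degree Turán spectra*, arXiv:2607.06518.
* [BT] R. Baber, J. Talbot, *New Turán densities for 3-graphs*, Electron. J. Combin. 19 (2012).
* [BEL] S. Burr, P. Erdős, L. Lovász, *On graphs of Ramsey type*, Ars Combin. 1 (1976).
* [E] P. Erdős, *On extremal problems of graphs and generalized graphs*, Israel J. Math. 2 (1964).
* [ES] M. El-Zahar, N. Sauer, *The chromatic number of the product of two 4-chromatic graphs is 4*, Combinatorica 5 (1985).
* [FR] P. Frankl, V. Rödl, *Hypergraphs do not jump*, Combinatorica 4 (1984).
* [GPRS] J. Gao, O. Pikhurko, M. Rong, S. Sun, *Rational codegree Turán density of hypergraphs*, arXiv:2601.00758.
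* [HM] M. Hochman, T. Meyerovitch, *A characterization of the entropies of multidimensional shifts of finite type*, Ann. of Math. 171 (2010).
* [Ko] K. Ko, *Complexity Theory of Real Functions*, Birkhäuser, 1991.
* [LL] H. Li, X. Liu, *Turing universality, computability, and incompleteness in hypergraph Turán theory*, arXiv:2609.04295.
* [LM] A. Lo, K. Markström, *ℓ-degree Turán density*, SIAM J. Discrete Math. 28 (2014).
* [LP1] X. Liu, O. Pikhurko, *Hypergraph Turán densities can have arbitrarily large algebraic degree*, arXiv:2207.05576.
* [LP2] X. Liu, O. Pikhurko, *Intervals of hypergraph Turán densities*, arXiv:2605.25914.
* [MZ] D. Mubayi, Y. Zhao, *Co-degree density of hypergraphs*, J. Combin. Theory Ser. A 114 (2007).
* [P] O. Pikhurko, *On possible Turán densities*, Israel J. Math. 201 (2014).
* [TZ] Q. Tang, W. Zhou, *Rational values and non-principality for ℓ-degree Turán densities of hypergraphs*, arXiv:2609.18927.
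* [XY] Y. Xiao, H. Yang, *Prescribed number fields in single degree Turán spectra*, arXiv:2611.41011.
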